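\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{{\bf R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sA}{\mathsf{A}}

\begin{document}

\title{Anharmonic Lattice Vibrations and Specific Heat}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Debye's $T^3$-law for the specific heat of a quantum crystal without the harmonic approximation. The crystal lattice is an arbitrary periodic graph. The potential energy has finite range, is uniformly convex in the relative displacements, and has bounded second derivatives; the anharmonicity need not be small. The constant in the law is Debye's, with sound velocities computed from the ground state energy of the strained crystal. The method combines the diffusion process attached to the ground state with stochastic homogenization.
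\end{abstract}

\section{Introduction}

The aim of this paper is to derive the low temperature behavior of the \emph{specific heat} of a crystalline solid whose lattice vibrations are \emph{anharmonic}.

Einstein \cite{E} explained in 1907 why the specific heat $C(T)$ tends to zero with the temperature. Debye \cite{D} found the correct rate in 1912 by treating the solid as an elastic body:
\begin{equation}\label{debye}
C(T)\sim\frac45\pi^4c_0\hslash^{-3}K^4T^3,\qquad
c_0=\frac{{\bf V}}{24\pi^3}\int_{S^2}\sum_{\alpha=1}^3\frac{d{\bf n}}{\omega_\alpha({\bf n})^3}.
\end{equation}
Here $K$ is the Boltzmann constant, ${\bf V}$ is the volume of a unit cell, and $\omega_\alpha({\bf n})$ are the velocities of sound in the direction ${\bf n}$. The lattice theory behind this formula is presented in \cite{BH}. Shubin and Sunada \cite{SS} proved (\ref{debye}) for a general crystal lattice with a \emph{quadratic} potential energy, assuming that the force constant matrices are symmetric, positive definite, and balanced at each atom. Such a system splits into independent oscillators, and the problem becomes one about the density of states of a periodic difference operator.

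With anharmonic terms there is no such splitting. Cooling does not make these terms small either, because the zero-point motion of the atoms remains. Physicists have nevertheless long held that (\ref{debye}) is exact if the $\omega_\alpha$ are the true velocities of sound at $T=0$. Barron and Klein \cite{BK} examined this in perturbation theory. G\"otze \cite{G} argued, by the methods of many-body physics and keeping the full anharmonicity, that the low-lying excitations are sound waves, that their velocities are given by the second derivatives of the ground state energy under homogeneous deformation, and that Debye's law follows. We know of no mathematical proof for an anharmonic model. The rigorous theory of quantum anharmonic crystals, surveyed in \cite{KKK}, is mainly concerned with Gibbs states and phase transitions of oscillators bound to their sites.

We shall prove these assertions for uniformly convex potentials with bounded second derivatives. Let $C_N(T)$ be the specific heat per cell of a periodic sample with $N^3$ cells. Our main result, Theorem \ref{main}, implies
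$$
\lim_{T\downarrow0}\ \limsup_{N\to\infty}\
\Big|\,T^{-3}C_N(T)-\frac45\pi^4c_0\hslash^{-3}K^4\Big|=0 .
$$
The $T^3$-law of \cite{SS} is the quadratic case, and its special conditions on the force constants are not needed. In general $c_0$ differs from the constant of the harmonic approximation. We also show that the low-lying spectrum of the full Hamiltonian converges to that of free phonons.

The difficulty is that the thermal energy, of order $T^4$, must be separated from a zero-point energy of order one, and then differentiated in $T$. We proceed as follows.

(1) Subtract the ground state energy exactly. This expresses the thermal energy through a quadratic function of a vector field $Y$, which is small by an entropy estimate.

(2) Show that the Hessians of the logarithms of the ground state and of the heat kernel act on long waves as they do in an elastic body.

(3) Deduce that $Y$ is almost linear, in a sense strong enough to compute the variance of the energy.

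\smallskip

Several ideas come from elsewhere. In imaginary time our system is a gradient field with convex action. For classical fields of this kind, Naddaf and Spencer \cite{NS} obtained the Gaussian scaling limit by homogenization; see also \cite{FS}, and \cite{AW} for the Hessian of the surface tension. In step (2) we use instead a linear-quadratic control problem with random coefficients, of the type studied by Bismut \cite{Bi}, together with the correctors and oscillating test functions of homogenization theory \cite{JKO}. Lemma \ref{trace} is a bound of the kind given by E.~Milman's spectral comparison theorem \cite{M}, and our proof uses the change of variables known as the Nicolai map \cite{Ni}. The differential inequality (\ref{gamma2}) is a form of a computation of L\'eonard \cite{Le}; see also \cite{Co}.

\section{Anharmonic crystal lattices}

As in \cite{SS}, a crystal lattice is a connected graph $X=(V,E)$ on which a lattice $L\subset\R^3$ acts freely with finite quotient. The masses $m(x)>0$ are $L$-invariant, and $m_0$ is the mass of a cell. Let $\mathcal F$ and $\mathcal F_1$ be sets of representatives for the orbits of vertices and of unoriented edges, and orient the edges in $\mathcal F_1$. Put
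$$
\cR_0=(\R^3)^{\mathcal F},\qquad \cR_1=(\R^3)^{\mathcal F_1}.
$$
The inner product of $\cR_0$ is weighted by the masses, and that of $\cR_1$ is the standard one. We regard a displacement $q:V\to\R^3$ as a map $L\to\cR_0$, and set
$$
\nabla q(\sigma)=\big(q(t(\sigma e))-q(o(\sigma e))\big)_{e\in\mathcal F_1}\in\cR_1 ,
$$
where $o$ and $t$ denote origin and terminus. We embed $\R^3$ in $\cR_0$ diagonally. For a $3\times3$ matrix $\xi$, the displacement $q(\sigma)=\xi\sigma$ has a constant gradient, denoted by $\hat\xi$. The gradients of $L$-invariant displacements form a subspace $\nabla\cR_0$ of $\cR_1$. By connectedness, $\hat\xi\in\nabla\cR_0$ only for $\xi=0$.

The potential energy of a cell is a smooth function $\Psi$ on $\cR_1$. Writing $a[p]=ap\cdot p$, we assume the following.

\smallskip
(H1) $\Psi''$ is bounded.

(H2) There is $\lambda>0$ such that, for every displacement $q$ and every finitely supported $u$,
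$$
\sum_{\sigma\in L}\Psi''(\nabla q(\sigma))[\nabla u(\sigma)]\ge\lambda\sum_{\sigma\in L}|\nabla u(\sigma)|^2 .
$$

\noindent{\bf Examples.} (1) Any $\Psi$ with $\lambda\le\Psi''\le\Lambda$, however large $\Lambda/\lambda$ is. No evenness is assumed, and many-body forces are allowed.

(2) Any quadratic $\Psi$ satisfying the stability condition (H2), and its perturbations by functions with small second derivatives. Here $\Psi$ itself need not be convex.

\medskip

Let $\cQ$ be the Euclidean space of $NL$-periodic displacements with center of mass zero, the inner product being summed over $L/NL$. The Hamiltonian on $L^2(\cQ)$ is
$$
H_N=-\frac{\hslash^2}2\Delta+\cV,\qquad \cV(q)=\sum_{\sigma\in L/NL}\Psi(\nabla q(\sigma)).
$$
Let $\mathcal E_N$ be its lowest eigenvalue. The thermal energy and the specific heat per cell are
$$
U_N(T)=\frac1{N^3}\Big(\frac{\tr H_Ne^{-H_N/KT}}{\tr e^{-H_N/KT}}-\mathcal E_N\Big),
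\qquad C_N(T)=\frac{\partial U_N}{\partial T}.
$$
We write $\mathcal E_N(\xi)$ for the lowest eigenvalue when $\nabla q$ is replaced by $\hat\xi+\nabla q$. Until Section \ref{sec:law} we take $\hslash=K=1$, which amounts to rescaling the masses and the temperature, and we put $\beta=1/T$.

Primes denote derivatives on $\cQ$, and $|u|_M^2=\langle Mu,u\rangle$. The symbol $\asymp$ means comparability with constants independent of $N$ and $\beta$. By cutting off a periodic $u$ outside a large box, we see that (H2) also holds with sums over $L/NL$ when $\nabla q$ and $u$ are periodic.

Let $L^*$ be the dual lattice and fix a small $k_0>0$. An \emph{acoustic wave} is a displacement $b\cos k\cdot\sigma$ or $b\sin k\cdot\sigma$ with $b\in\R^3$, $k\in2\pi N^{-1}L^*$ and $0<|k|\le k_0$. Let $\Gamma$ be the operator on $\cQ$ equal to $|k|$ on these waves and to $1$ on their orthogonal complement. Split $u=u^c+u^\perp$ according to $\cR_0=\R^3\oplus(\R^3)^\perp$. Joining vertices by paths, we find that $|\nabla u|^2$ is comparable to $|u^\perp|^2+\sum_j|u^c(\cdot+\tau_j)-u^c|^2$, where $\tau_1,\tau_2,\tau_3$ is a basis of $L$. Hence
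\begin{equation}\label{Gamma}
|\nabla u|\asymp|\Gamma u|,\qquad \cV''(q)\asymp\Gamma^2 .
\end{equation}
For every $r>0$, the operator $\Gamma$ has at most $C(Nr)^3$ eigenvalues in $(0,r]$.

\section{The ground state and the heat kernel}\label{sec:heat}

In this section $\cQ$ may be any Euclidean space, $\Omega$ any positive operator on it, and $\cV$ any smooth function with
$$
c^2\Omega^2\le\cV''\le C^2\Omega^2 .
$$
For the crystal we may take $\Omega=\Gamma$. Let $\cH=-\frac12\Delta+\cV-\mathcal E$, where $\mathcal E$ makes the lowest eigenvalue zero. Write the normalized ground state as $e^{-W}$ and the kernel of $e^{-t\cH}$ as $e^{-S_t(z,x)}$, and put $Z(t)=\tr e^{-t\cH}$. Then
\begin{equation}\label{HJ}
\partial_tS_t=\tfrac12\Delta_zS_t-\tfrac12|\partial_1S_t|^2+\cV(z)-\mathcal E ,
\end{equation}
and $W$ is a stationary solution of this equation. A bar indicates the same objects for the potential $\frac12|\Omega q|^2$. Thus $\bar W''=\Omega$, and by Mehler's formula
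\begin{equation}\label{mehler}
\bar S_t''[(u_0,u_1)]=\tfrac12|u_0+u_1|^2_{\Omega\tanh(t\Omega/2)}+\tfrac12|u_0-u_1|^2_{\Omega\coth(t\Omega/2)} .
\end{equation}

The following comparison goes back to Brascamp and Lieb \cite{BL}.

\begin{lemma}\label{hess}
$S_t''$ lies between the forms (\ref{mehler}) for $c\Omega$ and for $C\Omega$. Consequently $S_t''\asymp\bar S_t''$ and $c\Omega\le W''\le C\Omega$.
\end{lemma}

\begin{proof}
Put $\cV_\kappa=\cV-\frac12\kappa^2|\Omega q|^2$. By the Feynman--Kac formula, $e^{-S_t(z,x)}$ is a constant times the Mehler kernel for $\kappa\Omega$ times $\E\exp(-\int_0^t\cV_\kappa(l_s+b_s)ds)$. Here $l_s$ is linear in $(z,x)$, and $b$ is a Gaussian process whose law does not depend on $(z,x)$. For $\kappa=c$ the expectation is log-concave, by Pr\'ekopa's theorem that marginals of log-concave functions are log-concave. For $\kappa=C$ it is log-convex, by H\"older's inequality. Finally, $S_t(z,x)\to W(z)+W(x)$ as $t\to\infty$.
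\end{proof}

We shall often use the variance inequality of \cite{BL}: for a probability measure proportional to $e^{-\cS}$ with $\cS''\ge M>0$,
\begin{equation}\label{BL}
\Var f\le\E|f'|^2_{M^{-1}} .
\end{equation}
Applied to $f$ and $f^2$, it gives $\E f^4\le5|f'|^4_{M^{-1}}$ for linear $f$ with mean zero. All such measures below have Gaussian tails, and the integrands have polynomial growth. This justifies our integrations by parts and differentiations under the integral sign.

\begin{lemma}\label{trace}
$0\le\log Z(t)\le-\tr\log(1-e^{-ct\Omega})$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the time $t$ map of the flow $dq=-W'(q)ds+dB$, where $B$ is a Brownian motion. The density $p_t(z,\cdot)$ of $\Phi(z)$ satisfies $p_t(z,z)=e^{-S_t(z,z)}$. The map $\Phi$ is a strict contraction, so $z\mapsto z-\Phi(z)$ is a diffeomorphism. The $l$-th power of its Jacobian matrix $\Phi'$ is a limit of products of $n$ factors $\exp(-(lt/n)W'')$. H\"older's inequality for Schatten norms gives $|\tr(\Phi')^l|\le\tr e^{-clt\Omega}$. Therefore
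$$
-\log\det(1-\Phi')=\sum_{l\ge1}\frac1l\tr(\Phi')^l\le-\tr\log(1-e^{-ct\Omega}).
$$
For a probability density $\eta$, a change of variables now shows that $\int\E\,\eta(z-\Phi(z))dz\le\det(1-e^{-ct\Omega})^{-1}$. Let $\eta$ tend to the delta function and apply Fatou's lemma.
\end{proof}

The \emph{thermal loop} $(\phi_s)_{s\in\R/\beta{\bf Z}}$ is the process whose values at cyclically ordered times $s_j$ have density $Z(\beta)^{-1}\exp(-\sum_jS_{s_{j+1}-s_j}(\phi_{s_j},\phi_{s_{j+1}}))$. Given $\phi_0=z$ and $\phi_t=x$, its restriction to $[0,t]$ has the law of the \emph{bridge}
\begin{equation}\label{bridge}
dq_s=\alpha_sds+dB_s,\qquad \alpha_s=-\partial_1S_{t-s}(q_s,x),\qquad q_0=z .
\end{equation}
We allow $t=\infty$, with the convention $S_\infty(z,x)=W(z)$; all data at the second end are then omitted. By (\ref{HJ}) and It\^o's formula,
\begin{equation}\label{EL}
d\alpha_s=\cV'(q_s)ds+dM_s\qquad(s<t),
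\end{equation}
where $M$ is a martingale. Below, the filtration may contain information independent of $B$.

\begin{lemma}\label{LQ}
Let $0<t\le\infty$ and $w^\partial=(w^0,w^1)\in\cQ^2$. There is an adapted Lipschitz process $w$ with end values $w^\partial$ such that
\begin{equation}\label{LQeq}
\E\int_0^t\big(\langle\dot w,\dot u\rangle+\langle\cV''(q_s)w,u\rangle\big)ds=\langle S_t''(z,x)w^\partial,u^\partial\rangle
\end{equation}
for every adapted, absolutely continuous $u$ with $\E\int_0^t(|u|^2+|\dot u|^2)<\infty$ and nonrandom end values $u^\partial$. One may take $u=w$.
\end{lemma}

\begin{proof}
Let $S_{ij}$ be the blocks of $S''_{t-s}(q_s,x)$. Define $w$ by $w_0=w^0$ and $\dot w=-p$, where
$$
p=S_{11}w+S_{12}w^1,\qquad \tilde p=S_{21}w+S_{22}w^1 .
$$
Differentiating (\ref{HJ}) twice, we find that $S_{11}$, $S_{12}$, $S_{22}$ have drifts $S_{11}^2-\cV''$, $S_{11}S_{12}$, $S_{21}S_{12}$. Hence $p+\int\cV''w$ and $\tilde p$ are local martingales.

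Let $t<\infty$. By Lemma \ref{hess}, $S_r''$ differs from the Hessian of $|z-x|^2/2r$ by $O(r)$. Thus $(w-w^1)/(t-s)$ has a bounded derivative. It follows that $w_t=w^1$, that $p$ and $\tilde p$ are bounded, and that $p+\tilde p\to0$ as $s\uparrow t$. Integration by parts turns the left side of (\ref{LQeq}) into
$$
\langle p_0,u_0\rangle-\langle\E p_t,u_t\rangle=\langle p_0,u_0\rangle+\langle\tilde p_0,u_t\rangle ,
$$
which is the right side. For $t=\infty$, both $w$ and $p=W''w$ decay exponentially, and only the first term occurs.
\end{proof}

\section{Continuum limit of the quantized crystal}

We now construct the elastic constants. Take independent two-sided standard Brownian motions $B(s,\sigma)$, $\sigma\in L$, with values in $\cR_0$. Let $\mathcal L_\infty$ be the space of square integrable random vectors determined by their increments before time $0$. For finite $N$, let $\mathcal L_N$ be the subspace involving only the $\sigma$ in a centered fundamental box for $NL$; when working in $\mathcal L_N$ we extend this noise periodically. By shifting the noise, each $f\in\mathcal L_N$ generates a stationary adapted field $f(s,\sigma)$. This defines $\nabla f$ and the adjoint $\nabla^*$.

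Let $-\partial$ be the generator of the semigroup $f\mapsto f(-r,0)$. The adjoint semigroup sends $f$ to the conditional expectation of $f(r,0)$ given the past of time $0$. Hence $\psi(s,\sigma)+\int_0^s\partial^*\psi(r,\sigma)dr$ is a martingale for $\psi$ in the domain of $\partial^*$.

We call $f$ \emph{local} if it involves finitely many $\sigma$. Then $\nabla f$ and $\nabla^*f$ do not depend on $N$ for large $N$. Local elements form cores for $\partial$ and $\partial^*$, since projection onto $\mathcal L_N$ commutes with both semigroups. For $\chi$ with values in $\cR_0$ and $\psi$ with values in $\cR_1$, put
$$
D\chi=(\partial\chi,\nabla\chi),\qquad \curl\psi=(\nabla^*\psi,-\partial^*\psi).
$$
Let $\cP_N$ be the closure of the range of $D$ in $\mathcal L_N$, for $N\le\infty$. A pair $\gamma=(\gamma_0,\gamma_1)$ is orthogonal to all curls exactly when $\partial\gamma_1=\nabla\gamma_0$; we then call it \emph{closed}.

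\begin{lemma}\label{hodge}
$\cP_N$ consists of the closed $\gamma$ with $\E\gamma\in\{0\}\times\nabla\cR_0$. Moreover:

$1)$ Weak limits of elements of $\cP_N$, as $N\to\infty$, belong to $\cP_\infty$.

$2)$ If $j\perp\cP_\infty$, then $j-\E j$ is a limit of curls of local elements.
\end{lemma}

\begin{proof}
The two conditions hold for $D\chi$ and are preserved under limits. Conversely, assume them, and put $R_\epsilon f=\int_0^\infty e^{-\epsilon r}f(-r,0)dr$. Then
$$
DR_\epsilon\gamma_0=\gamma-\epsilon R_\epsilon\gamma\longrightarrow\gamma-\E\gamma\qquad(\epsilon\downarrow0),
$$
because the time shift is ergodic. Also $\E\gamma$ is $D$ of a constant. So $\gamma\in\cP_N$.

Testing with local curls gives 1). If $\gamma$ is closed, so is $\gamma-\E\gamma$, which therefore lies in $\cP_\infty$. Thus $j-\E j$ is orthogonal to every closed $\gamma$, and 2) follows.
\end{proof}

Let $O$ be the stationary solution of $dO=-O\,ds+dB$ at each $\sigma$. On the affine space $\mathcal G_N=(-O,\nabla O)+\cP_N$ consider
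$$
J_\xi(g)=\E\big[\tfrac12|g_0|^2+\Psi(\hat\xi+g_1)\big].
$$
This functional is uniformly convex, with a constant independent of $N$. For finite $N$ this follows from stationarity and the periodic form of (H2). For $N=\infty$ it follows by approximation with local elements. Let $g^N$ be the minimizer.

For finite $N$, let $q^*$ be the stationary solution of $dq^*=-W'(q^*)ds+dB^\circ$ for the crystal with strain $\xi$, where $B^\circ$ is the projection of the periodic noise onto $\cQ$. Since the flow is a contraction, $q^*$ is a function of the past noise. Its law is $e^{-2W}dq$.

\begin{lemma}\label{conv}
For finite $N$, $g^N$ generates the field $(-W'(q^*),\nabla q^*)$, and $J_\xi(g^N)=N^{-3}\mathcal E_N(\xi)$. Moreover $g^N\to g^\infty$ in $L^2$.
\end{lemma}

\begin{proof}
Put $\alpha=-W'(q^*)$. The pair $(\alpha+O,\nabla(q^*-O))$ satisfies the conditions of Lemma \ref{hodge}, so $(\alpha,\nabla q^*)\in\mathcal G_N$. By (\ref{EL}) and stationarity,
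$$
0=\frac d{ds}\E\langle\alpha,\chi\rangle=\E\big[\langle\alpha,\partial\chi\rangle+\langle\cV'(q^*),\chi\rangle\big].
$$
This is the Euler--Lagrange equation of $J_\xi$. Also $\E[\frac12|W'|^2+\cV]$ is the energy of the ground state.

Choose $\tilde g=(-O,\nabla O)+D\chi$, with $\chi$ local, within $\epsilon$ of $g^\infty$. For large $N$ it lies in $\mathcal G_N$, and uniform convexity gives
$$
c\|\tilde g-g^N\|^2\le\langle J_\xi'(\tilde g),\tilde g-g^N\rangle .
$$
So $\tilde g-g^N$ is bounded, and its weak limits lie in $\cP_\infty$. Since $J_\xi'(\tilde g)$ is within $C\epsilon$ of $J_\xi'(g^\infty)\perp\cP_\infty$, we get $\limsup\|\tilde g-g^N\|\le C\epsilon$.
\end{proof}

Thus the ground state energy per cell,
$$
\mathsf e(\xi)=\lim_{N\to\infty}N^{-3}\mathcal E_N(\xi)=\min_{\mathcal G_\infty}J_\xi ,
$$
exists. From now on $g^N$ and $q^*$ refer to $\xi=0$. Put $a_N=\Psi''(g_1^N)$ and $a=a_\infty$, so that $a_N\to a$ boundedly in probability. Define the symmetric bilinear form $\sA$ by
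\begin{equation}\label{cell}
\sA(\xi,\xi)=\min_{\gamma\in\cP_\infty}\E\big[|\gamma_0|^2+a[\hat\xi+\gamma_1]\big].
\end{equation}
The minimizer $\gamma^\xi$ is linear in $\xi$, and the \emph{flux} $j^\xi=(\gamma_0^\xi,a(\hat\xi+\gamma_1^\xi))$ is orthogonal to $\cP_\infty$. It follows that
\begin{equation}\label{flux}
\E j^\xi=(0,\bar\jmath^{\,\xi}),\qquad \bar\jmath^{\,\xi}\perp\nabla\cR_0,\qquad \bar\jmath^{\,\xi}\cdot\hat\xi'=\sA(\xi,\xi').
\end{equation}

\begin{proposition}\label{elastic}
As $\xi\to0$,
$$
\mathsf e(\xi)=\mathsf e(0)+\E\Psi'(g_1^\infty)\cdot\hat\xi+\tfrac12\sA(\xi,\xi)+o(|\xi|^2).
$$
Moreover $\sA(b\otimes k,b\otimes k)\ge c|b|^2|k|^2$, where $(b\otimes k)\sigma=(k\cdot\sigma)b$.
\end{proposition}

\begin{proof}
Put $g=g^\infty+\gamma^\xi$. By dominated convergence, $J_\xi'(g)=J_0'(g^\infty)+j^\xi+o(|\xi|)$ in $L^2$. The first two terms are orthogonal to $\cP_\infty$, so uniform convexity gives $J_\xi(g)=\mathsf e(\xi)+o(|\xi|^2)$. Taylor's formula for $J_\xi(g)$ yields the expansion.

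Next let $k\in2\pi L^*$, $\xi=b\otimes k$, and let $\chi$ be local. The periodic displacement
$$
u(\sigma)=e^{\sqrt{-1}\,k\cdot\sigma/N}\big(-\sqrt{-1}\,Nb+\chi(0,\sigma)\big)
$$
has gradient $e^{\sqrt{-1}\,k\cdot\sigma/N}(\hat\xi+\nabla\chi)+O(1/N)$. Apply (H2) at $q^*$ to its real and imaginary parts, and let $N\to\infty$. We obtain
$$
\E\,a[\hat\xi+\nabla\chi]\ge\lambda\E|\hat\xi+\nabla\chi|^2\ge\lambda\,{\rm dist}(\hat\xi,\nabla\cR_0)^2\ge c|\xi|^2 .
$$
Homogeneity and continuity extend the bound to all $k$.
\end{proof}

So $\sA$ is the \emph{elastic constant tensor at zero temperature}. Define the positive definite matrix $A(k)$, for $k\neq0$, by
\begin{equation}\label{acoustic}
A(k)[b]=m_0^{-1}\sA(b\otimes k,b\otimes k),
\end{equation}
and denote its eigenvalues by $\omega_\alpha(k)^2$, $\alpha=1,2,3$. These are the $\omega_\alpha$ in (\ref{debye}).

From now on $\Omega$ is the operator on $\cQ$ which acts as $A(k)^{1/2}$ on acoustic waves and as $1$ on their orthogonal complement. It commutes with $\Gamma$ and is comparable to it, so Section \ref{sec:heat} applies with this $\Omega$. The barred objects describe Debye's model of our crystal.

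\section{Response to long waves}

In this section and the next, $\beta\to\infty$ and $N/\beta$ is bounded below. Fix $\delta\in(0,1)$, and let $P$ be the spectral projection of $\beta\Omega$ for $[\delta,\delta^{-2}]$. For large $\beta$, its range is spanned by acoustic waves with $|k|$ of order $1/\beta$.

Let $v$ be a random vector in the range of $P$, possibly depending on the thermal loop. We say that $v$ has \emph{size} $\vartheta$ if
$$
\E|(Mv)(\sigma)|^4\le\|M\|^4\vartheta^4N^{-6}
$$
for every $\sigma$ and every translation invariant linear map $M$ from the range of $P$ to $\ell^2(L/NL)$. A pair has size $\vartheta$ if both components do. A normalized acoustic wave in the range of $P$ has bounded size.

\begin{proposition}\label{hom}
Uniformly in $t\in[\beta/16,\beta/2]\cup\{\infty\}$ and in $v$ of size $\vartheta$,
$$
\E\big|\big(S_t''(\phi_0,\phi_t)-\bar S_t''\big)v\big|^2_{(\bar S_t'')^{-1}}=o(\vartheta^2/\beta).
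$$
For $t=\infty$ the left side means $\E|(W''(\phi_0)-\Omega)v|^2_{\Omega^{-1}}$.
\end{proposition}

\begin{proof}
Take the noise $B$ independent of $(\phi,v)$, and write $\E_B$ for integration over $B$ alone. Let $q$ be the bridge (\ref{bridge}) from $\phi_0$ to $\phi_t$, driven by $B^\circ$. Fix a small $\epsilon>0$. Choose a smooth $\eta(s)\in[0,1]$ with $|\dot\eta|\le C_\epsilon/\beta$, supported in $[\epsilon\beta,t-\epsilon\beta]\cap[0,2\beta/\epsilon]$, and equal to $1$ on $[2\epsilon\beta,t-2\epsilon\beta]\cap[0,\beta/\epsilon]$. Constants in this proof may depend on $\delta$.

\smallskip
\emph{Step 1. The bridge is close to $q^*$.} We first check that
\begin{equation}\label{second}
\E|\phi_s|^2+\E|q^*_s|^2\le CN^3 .
\end{equation}
By (\ref{BL}) and Lemma \ref{hess}, the variances are at most $C\tr(\Omega^{-1}+\beta^{-1}\Omega^{-2})\le CN^3$. By convexity of $\log Z$ and Lemma \ref{trace},
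$$
\E\cV(\phi_s)\le\mathcal E_N+2\beta^{-1}\log Z(\beta/2)\le CN^3 ,
$$
and likewise $\E\cV(q_s^*)\le\mathcal E_N$. Since $\cV(q)\ge c|\nabla q|^2-CN^3$, the means of $\phi_s$ and $q^*_s$ have squared gradients at most $CN^3$. These means are $L$-invariant, so (\ref{Gamma}) gives (\ref{second}).

It follows that $\E|q_s-q_s^*|^2\le CN^3$. Indeed, for finite $t$ the variable $q_s$ has the law of $\phi_s$, and for $t=\infty$ the flow is a contraction. The difference $q-q^*$ is absolutely continuous, and (\ref{EL}) and (H2) give
$$
\frac12\frac{d^2}{ds^2}\E|q-q^*|^2\ge\lambda\E|\nabla(q-q^*)|^2 .
$$
Integrate this against a cutoff equal to $1$ on the support of $\eta$. We find that the average of $\E|\nabla(q-q^*)(s,\sigma)|^2$, over $s$ in that support and over $\sigma$, is at most $C_\epsilon\beta^{-2}$. Now $\nabla q^*(s,\sigma)$ is bounded in $L^2$, and $\Psi''$ is bounded and continuous. Therefore
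\begin{equation}\label{close}
\text{the same average of }\ \E|\Psi''(\nabla q)-a_N|^4\ \text{ tends to }0 .
\end{equation}

\smallskip
\emph{Step 2. A test function.} Let $\mathsf m_i$ be the nine matrix units, and put $\bar\jmath_i=\bar\jmath^{\,\mathsf m_i}$. By Lemma \ref{hodge} and the convergence $a_N\to a$, there are local $\chi_i,\psi_i$, independent of $N$, such that for large $N$
\begin{equation}\label{corr}
\E\big|\big(\partial\chi_i,a_N(\hat{\mathsf m}_i+\nabla\chi_i)\big)-(0,\bar\jmath_i)-\curl\psi_i\big|^2\le\epsilon .
\end{equation}
Let $\bar u$ solve $\ddot{\bar u}=\Omega^2\bar u$ with end values $v$, decaying if $t=\infty$. It is a trigonometric polynomial in $\sigma$; let $\xi(s,\sigma)=\sum\xi_i\mathsf m_i$ be its Jacobian matrix. Each $\xi_i(s,\cdot)$ is obtained from $v$ by translation invariant maps of norm at most $C\beta^{-1}e^{-\delta s/\beta}$. For $\dot\xi$, for differences of $\xi$ in $\sigma$, and for $\nabla\bar u-\hat\xi$, this bound improves by a factor $\beta^{-1}$. Set
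$$
\zeta_i=\eta\xi_i,\qquad u=\bar u+\sum_i\zeta_i\chi_i .
$$
Call a random field $r$ \emph{small} if $\E\int_0^t|r|^2ds\le(C\epsilon+o(1))\vartheta^2/\beta$, with $C$ independent of $\epsilon$. We claim that
\begin{equation}\label{twoscale}
\big(\dot u,\Psi''(\nabla q)\nabla u\big)=\big(\dot{\bar u},\bar\jmath^{\,\xi}\big)+\sum_i\zeta_i\curl\psi_i+r,\qquad r\text{ small}.
\end{equation}
The fields $(1-\eta)\xi$ and $\nabla\bar u-\hat\xi$ are small. So are the terms in which a derivative or a difference falls on $\zeta_i$, and the product of $\zeta_i$ with the error in (\ref{corr}). Here we use that $\zeta_i$ is independent of $B$.

It remains to consider $\zeta_i\,\mathsf d f$, where $\mathsf d=\Psi''(\nabla q)-a_N$ and $f=\hat{\mathsf m}_i+\nabla\chi_i$. At each point $(s,\sigma)$ and for each $R>0$,
$$
\E|\zeta_i\mathsf df|^2\le R^2(\E\zeta_i^4)^{1/2}(\E|\mathsf d|^4)^{1/2}+C\,\E\zeta_i^2\ \E\big[|f|^21_{|f|>R}\big].
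$$
Sum over $\sigma$ and integrate in $s$. Using (\ref{close}) and the definition of size, and taking $R$ large, we obtain (\ref{twoscale}).

\smallskip
\emph{Step 3. Testing.} Fix $(\phi,v)$. Given $w^\partial$, let $w$ be the process in Lemma \ref{LQ}, and put $Dw=(\dot w,\nabla w)$. Taking $w$ itself as the test function gives
\begin{equation}\label{Dw}
\E_B\int_0^t|Dw|^2ds\le C|w^\partial|^2_{\bar S_t''}.
\end{equation}
Taking instead the projection of $u$ onto $\cQ$, we see that $\langle S_t''v,w^\partial\rangle$ is $\E_B\int_0^t$ of the inner product of (\ref{twoscale}) with $Dw$.

Since $w$ is adapted, the martingale property of $\psi_i$ gives
$$
\E_B\int_0^t\langle\zeta_i\curl\psi_i,Dw\rangle ds
=\E_B\int_0^t\big\langle\psi_i,\nabla(\zeta_i\dot w)-\zeta_i\nabla\dot w-\dot\zeta_i\nabla w\big\rangle ds .
$$
This is the pairing of $Dw$ with a small field.

For the term $\bar\jmath^{\,\xi}$ we use Fourier series in $\sigma$. On a component $w_k=w_k^c+w_k^\perp$, the operator $\nabla$ acts as $\sqrt{-1}\,(w_k^c\otimes k)^\wedge$, up to an element of the complexification of $\nabla\cR_0$ and an error $O(|k||w_k^\perp|+|k|^2|w_k^c|)$. By (\ref{flux}), (\ref{acoustic}) and (\ref{Gamma}),
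$$
\big|\langle\bar\jmath^{\,\xi},\nabla w\rangle-\langle\Omega^2\bar u,w\rangle\big|\le C\beta^{-1}|\xi|\,|\nabla w| .
$$
Finally, integration by parts gives
$$
\int_0^t\big(\langle\dot{\bar u},\dot w\rangle+\langle\Omega^2\bar u,w\rangle\big)ds=\langle\bar S_t''v,w^\partial\rangle .
$$
With (\ref{Dw}), these relations show that
$$
|\langle(S_t''-\bar S_t'')v,w^\partial\rangle|\le\varrho\,|w^\partial|_{\bar S_t''}\quad\text{for all }w^\partial,
$$
where $\varrho$ depends on $(\phi,v)$ and $\E\varrho^2\le(C\epsilon+o(1))\vartheta^2/\beta$. Since $\epsilon$ is arbitrary, the proposition follows.
\end{proof}

\section{Computation of the internal energy and its variance}

Divide time by $\beta$ and displacements by $\sqrt\beta$. This replaces $\cH$, $\Omega$, $W''$, $S''$ by $\beta$ times themselves, and we keep the same letters. Thus $\cH=\beta(H_N-\mathcal E_N)$, the loop has period $1$, and $P=1_{[\delta,\delta^{-2}]}(\Omega)$. The error in Proposition \ref{hom} becomes $o(\vartheta^2)$. Put
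$$
\nu=(N/\beta)^3,\qquad P^<=1_{(0,\delta)}(\Omega),\qquad P^>=1_{(\delta^{-2},\infty)}(\Omega).
$$
Counting eigenvalues and using Lemma \ref{trace}, we have
\begin{equation}\label{count}
\tr\Omega^p1_{(0,r]}(\Omega)\le C_pr^{3+p}\nu\quad(p>-3),\qquad \log Z(t)\le C_t\nu .
\end{equation}
In this section $C$ is independent of $\delta$, and $o(\nu)$ refers to $\beta\to\infty$ with $\delta$ fixed.

Set $\Theta=\min(\Omega,\Omega^2)$, and define $Q$ on $\cQ^2$ by
$$
|(u_0,u_1)|_Q^2=|u_0-u_1|^2+|u_0|^2_\Theta+|u_1|_\Theta^2 .
$$
By Lemma \ref{hess}, $S_t''\asymp\bar S_t''\asymp Q$ for $1/16\le t\le1$. Also $|(u,0)|_Q\asymp|u|_{1+\Omega}$. In (\ref{BL}) we may therefore take a multiple of $\Theta$ for $M$ when the variable is $\phi_0$, and a multiple of $Q$ when it is $(\phi_0,\phi_t)$ with $1/16\le t\le1/2$.

We fix an orthonormal eigenbasis of $\Omega$ in which the vectors $f$ spanning the ranges of $P$ and $P^<$ are acoustic waves. The mean of a translation covariant function of the loop is $L$-invariant, hence orthogonal to these $f$. In particular $P\phi_s$ has mean zero. The fourth moment bound after (\ref{BL}) then shows that bounded functions of $\Omega$ applied to $P\phi_s$ have size $C_\delta\sqrt\nu$, and so do finite sums of such vectors.

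\medskip

We now express the energy through the vector field
$$
Y_t(z,x)=W'(z)-\partial_1S_t(z,x).
$$
Let $I=[\frac18,\frac38]$. For $s\in I$ write $x=\phi_0$, $z=\phi_s$, $y=\phi_{1/2}$, and
$$
Y^-=Y_s(z,x),\qquad Y^+=Y_{1/2-s}(z,y),\qquad F_s=\tfrac12\langle Y^-,Y^+\rangle .
$$
The operator $\mathsf b\varphi=\varphi'+\varphi W'$ satisfies $\cH=\frac12\mathsf b^*\mathsf b$ and $\mathsf be^{-S_t(\cdot,x)}=Y_te^{-S_t}$. Hence
$$
h(x,y):=\E[F_s\,|\,x,y]
$$
is the kernel of $\cH e^{-\cH/2}$ divided by that of $e^{-\cH/2}$. It does not depend on $s$. Its first two moments are the first two moments of $\cH$ in the Gibbs state, so
\begin{equation}\label{h}
\E h=\beta N^3U_N(T),\qquad \Var h=N^3C_N(T).
\end{equation}

Let $\bar Y_t(z,x)=P(\Omega z-\partial_1\bar S_t(z,x))$, and define $\bar Y^\pm$ and $\bar F_s$ accordingly. When no arguments are shown, $Y_t$ and $\bar Y_t$ are evaluated at $(\phi_0,\phi_t)$, and $W''$ at $\phi_0$.

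\begin{lemma}\label{apriori}
$\displaystyle\int_{1/16}^{1/2}\E|Y_t|^2_{1+\Omega}\,dt\le C\nu$. Moreover, for every orthogonal projection $\Pi$,
\begin{equation}\label{gamma2}
-\frac d{dt}\E|\Pi Y_t|^2\ge2\E\langle\Pi Y_t,W''Y_t\rangle\qquad(0<t<1).
\end{equation}
\end{lemma}

\begin{proof}
Put $\ell_t(z,x)=W(z)+W(x)-S_t(z,x)$, so that $Y_t=\partial_1\ell_t$. Given $\phi_0$, the loop is the bridge from $\phi_0$ to itself. Evaluate $\ell_{1-s}$ and $Y_{1-s}$ at $(\phi_s,\phi_0)$. By (\ref{HJ}) and It\^o's formula,
$$
d\ell=\tfrac12|Y|^2ds+\langle Y,dB\rangle,\qquad dY=W''(\phi_s)Y\,ds+\partial_1^2\ell\,dB .
$$
The second equation gives (\ref{gamma2}).

The kernel $e^{\ell_t}$ is positive definite, so $2\ell_t(z,x)\le\ell_t(z,z)+\ell_t(x,x)$. The first equation and Jensen's inequality give
\begin{align*}
\frac12\int_t^1\E|Y_r|^2dr&=\E\ell_t(\phi_0,\phi_t)-\E\ell_1(\phi_0,\phi_0)\\
&\le\E(\ell_t-\ell_1)(\phi_0,\phi_0)\le\log\frac{Z(t)}{Z(1)} .
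\end{align*}
For $t=1/32$ this is at most $C\nu$. To bound the integral of $\E|Y_t|_\Omega^2$, integrate (\ref{gamma2}), with $\Pi=1$, against a cutoff supported in $(\frac1{32},1)$.
\end{proof}

\begin{lemma}\label{linear}
We have
$$
\int_I\E|Y_t-\bar Y_t|^2dt\le C\delta\nu+o(\nu),\qquad
\int_I\E|Y_t-\bar Y_t|_\Omega^2dt\le C\delta^2\nu+o(\nu).
$$
\end{lemma}

\begin{proof}
Let $1/16\le t\le1/2$. Suppose that $G$ is symmetric with $\|\Omega^{-1/2}G\Omega^{-1/2}\|\le C$, and that $\Pi\le1_{(0,r]}(\Omega)$ is a spectral projection. For $0<\kappa\le1$ we have $\Theta^{-1}\le\kappa^{-1}\Omega^{-1}+\Omega^{-2}1_{(0,\kappa)}(\Omega)$. Hence, by (\ref{count}), the Hilbert--Schmidt norms satisfy
\begin{equation}\label{HS}
\|\Theta^{-1/2}G\Pi\|_{HS}^2\le\kappa^{-1}\|\Omega^{-1/2}G\Pi\|^2_{HS}+Cr\kappa^2\nu .
\end{equation}

\emph{Low frequencies.} Apply (\ref{BL}) to each component $\langle\cdot,f\rangle$ of $P^<Y_t$. The part $\partial_1S_t$ has variance at most $C|(f,0)|_Q^2\le C$. The part $W'$ contributes in total at most $C\E\|\Theta^{-1/2}W''P^<\|^2_{HS}$. By (\ref{HS}) with $\kappa=1$,
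\begin{equation}\label{low}
\E|P^<Y_t|^2\le C\delta\nu,\qquad \E|P^<Y_t|^2_\Omega\le C\delta^2\nu .
\end{equation}

\emph{Middle frequencies.} Argue in the same way for
$$
PY_t-\bar Y_t=P(W'-\bar W')-P(\partial_1S_t-\partial_1\bar S_t).
$$
By Proposition \ref{hom}, applied to the waves $f$, the second part contributes $o(\nu)$. By (\ref{HS}) with $G=W''-\Omega$, the first contributes at most $\kappa^{-1}o(\nu)+C\delta^{-2}\kappa^2\nu$. Since $\kappa$ is arbitrary,
\begin{equation}\label{mid}
\E|PY_t-\bar Y_t|^2_{1+\Omega}=o(\nu).
\end{equation}

\emph{High frequencies.} In (\ref{gamma2}) take $\Pi=P^>$, and write
$$
Y_t=P^>Y_t+\bar Y_t+(PY_t-\bar Y_t)+P^<Y_t .
$$
We have $\langle P^>Y_t,W''\bar Y_t\rangle=\langle P^>Y_t,(W''-\Omega)\bar Y_t\rangle$, and $\bar Y_t$ has size $C_\delta\sqrt\nu$. So Proposition \ref{hom}, (\ref{low}), (\ref{mid}) and the Cauchy--Schwarz inequality give
$$
c\,\E|P^>Y_t|^2_\Omega\le-\frac d{dt}\E|P^>Y_t|^2+C\delta^2\nu+o(\nu).
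$$
Integrate against a cutoff equal to $1$ on $I$ and supported in $(\frac1{16},\frac12)$. Since $|P^>Y_t|^2\le\delta^2|Y_t|^2_\Omega$, Lemma \ref{apriori} gives $\int_I\E|P^>Y_t|_\Omega^2dt\le C\delta^2\nu+o(\nu)$. Adding the three ranges proves the lemma.
\end{proof}

Define
$$
\bar h(x,y)=4\int_I\E[\bar F_s\,|\,x,y]\,ds ,
$$
where the conditional expectation is still that of the anharmonic loop.

\begin{lemma}\label{gauss}
$$
\E\bar h=\tr P\frac\Omega{e^\Omega-1}+o(\nu),\qquad
\Var\bar h=\tr P\frac{\Omega^2e^\Omega}{(e^\Omega-1)^2}+o(\nu).
$$
\end{lemma}

\begin{proof}
Let $\bar F^*_{s'}$ be defined like $\bar F_{s'}$, but with $z=\phi_{1-s'}$. Given $(x,y)$, the two halves of the loop are independent and, after reflection, identically distributed. Thus $\Var\bar h$ is the average of $\Cov(\bar F_s,\bar F^*_{s'})$ over $s,s'\in I$. For the harmonic loop, this covariance and $\E\bar F_s$ equal the two traces, by (\ref{h}) applied to the oscillators in the range of $P$. It therefore suffices to compare them with their Gaussian values, uniformly in $s,s'$.

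Let $e^{-\cS}$ be the density of $\varphi=(\phi_0,\phi_s,\phi_{1/2},\phi_{1-s'})$, and let $\cM\asymp\cS''$ be the corresponding harmonic Hessian. Our two variables have the form $f_i=\frac12\langle G_i\varphi,\varphi\rangle$. Here $G_i$ is a symmetric $4\times4$ matrix of functions of $\Omega$, supported on the range of $P$ and of norm at most $C_\delta$. By (\ref{BL}), applied to each component, and Proposition \ref{hom},
$$
r=P(\cS'-\cM\varphi)\quad\text{satisfies}\quad\E|r|^2=o(\nu).
$$
For any matrix $G$ of the above kind, symmetric or not, put $u=\cM^{-1}G\varphi$. Then
$$
\langle u,\cS'\rangle=\langle G\varphi,\varphi\rangle+\langle u,r\rangle .
$$
Integration by parts gives $\E\langle u,\cS'\rangle=\tr\cM^{-1}G$. Since $\E|u|^2\le C_\delta\nu$, we get $\E\langle G\varphi,\varphi\rangle=\tr\cM^{-1}G+o(\nu)$.

Now take $G=G_1$. The gradient of $\langle u,r\rangle$ is $G_1\cM^{-1}r+(\cS''-\cM)u$, and $u$ has size $C_\delta\sqrt\nu$. So $\Var\langle u,r\rangle=o(\nu)$, by (\ref{BL}) and Proposition \ref{hom}. Also $\Var f_2\le C_\delta\nu$. A second integration by parts gives $\Cov(\langle u,\cS'\rangle,f_2)=\E\langle u,G_2\varphi\rangle$. Consequently
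$$
\Cov(f_1,f_2)=\tfrac12\tr(\cM^{-1}G_1\cM^{-1}G_2)+o(\nu),
$$
which is the Gaussian value up to $o(\nu)$.
\end{proof}

The next lemma allows us to pass from the energy to the specific heat.

\begin{lemma}\label{variance}
$\Var(h-\bar h)\le C\delta\nu+o(\nu)$.
\end{lemma}

\begin{proof}
Put $G_s=F_s-\bar F_s$. Its derivative with respect to $(x,z,y)$ in the direction $(u_x,u_z,u_y)$ is
\begin{equation}\label{DG}
\tfrac12\big(\langle u_z,{\bf a}\rangle-\langle(u_z,u_x),{\bf b}^-\rangle-\langle(u_z,u_y),{\bf b}^+\rangle\big),
\end{equation}
where
\begin{align*}
{\bf a}&=W''(z)(Y^-+Y^+)-\Omega(\bar Y^-+\bar Y^+),\\
{\bf b}^-&=S_s''(z,x)(Y^+,0)-\bar S_s''(\bar Y^+,0),\\
{\bf b}^+&=S_{1/2-s}''(z,y)(Y^-,0)-\bar S_{1/2-s}''(\bar Y^-,0).
\end{align*}
Write $Y^\pm=(Y^\pm-\bar Y^\pm)+\bar Y^\pm$. Apply Lemmas \ref{hess} and \ref{linear} to the first part, and Proposition \ref{hom} to the second. We obtain
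\begin{equation}\label{ab}
\int_I\E|{\bf a}|^2_{\Omega^{-1}}ds\le C\delta^2\nu+o(\nu),\qquad
\int_I\E|{\bf b}^\pm|^2_{Q^{-1}}ds\le C\delta\nu+o(\nu).
\end{equation}

Let $\widehat\E$ denote expectation given $(x,y)$. The conditional density of $z$ is proportional to $e^{-\cS}$, where now $\cS=S_s(z,x)+S_{1/2-s}(z,y)$. Its Hessian in $z$ is comparable to $1+\Omega$. To differentiate $\widehat\E G_s$ in a direction $(u_0,u_1)$ of $Q$-norm one, translate the integration variable $z$ together with $x$. If $\mathsf D$ denotes the derivative in the direction $(u_x,u_z,u_y)=(u_0,u_0,u_1)$, the result is
$$
\widehat\E\,\mathsf DG_s-\widehat{\Cov}(G_s,\mathsf D\cS).
$$
By (\ref{BL}) and (\ref{DG}),
$$
\widehat{\Var}(\mathsf D\cS)\le C,\qquad
\widehat{\Var}(G_s)\le C\,\widehat\E\big(|{\bf a}|^2_{\Omega^{-1}}+|{\bf b}^-|^2_{Q^{-1}}+|{\bf b}^+|^2_{Q^{-1}}\big).
$$
Note also that $|(u_0,u_0)|_Q\le\sqrt2$ and $|u_0|_\Theta\le1$. Average over $s\in I$, take the supremum over $(u_0,u_1)$, and apply (\ref{BL}) to the law of $(x,y)$. In view of (\ref{ab}),
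\begin{equation}\label{almost}
\Var(h-\bar h)\le C\delta\nu+o(\nu)+C\,\E|\hat{\bf a}|^2_{\Theta^{-1}},\qquad
\hat{\bf a}=\int_I\widehat\E\,{\bf a}\,ds .
\end{equation}
Since $\Theta^{-1}\le\delta^{-1}\Omega^{-1}+\Omega^{-2}P^<$, it remains by (\ref{ab}) to bound $\E|\Omega^{-1}P^<\hat{\bf a}|^2$.

For this we use an exact identity. We have $Y^-+Y^+=2W'-\partial_z\cS$. Integration by parts in $z$, and the gradient of the equation (\ref{HJ}) for $W$, give
$$
\widehat\E\big[W''(Y^-+Y^+)\big]=\widehat\E\big[2W''W'-\Delta W'\big]=2\,\widehat\E\,\cV'(\phi_s).
$$
Translating the path in the Feynman--Kac formula shows that $(\partial_1+\partial_2)S_t$ is the expectation of $\int_0^t\cV'(q_s)ds$ along the bridge. Since $P^<\Omega\bar Y^\pm=0$, it follows that
$$
P^<\hat{\bf a}=2P^<\,\widehat\E\big[(\partial_1+\partial_2)S_{1/4}(\phi_{1/8},\phi_{3/8})\big].
$$
Let $f$ be a basis vector with eigenvalue $\omega<\delta$. The variable $\langle(\partial_1+\partial_2)S_{1/4},f\rangle$ has mean zero, and by (\ref{BL}) its variance is at most $C|(f,f)|_Q^2\le C\omega^2$. Therefore
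$$
\E|\Omega^{-1}P^<\hat{\bf a}|^2\le C\tr P^<\le C\delta^3\nu .
$$
Together with (\ref{almost}), this proves the lemma.
\end{proof}

\section{Derivation of the $T^3$-law}\label{sec:law}

Lemmas \ref{apriori} and \ref{linear} and the Cauchy--Schwarz inequality give
$$
|\E h-\E\bar h|\le C\sqrt\delta\,\nu+o(\nu).
$$
By (\ref{count}), removing $P$ from the traces in Lemma \ref{gauss} changes them by at most $C\delta\nu$, and both traces are $O(\nu)$. Combine this with Lemmas \ref{gauss} and \ref{variance}, let $\beta\to\infty$, and then let $\delta\downarrow0$. We find
$$
\E h=\tr\frac\Omega{e^\Omega-1}+o(\nu),\qquad \Var h=\tr\frac{\Omega^2e^\Omega}{(e^\Omega-1)^2}+o(\nu).
$$
Up to $o(\nu)$, these traces are sums over the numbers $\beta\omega_\alpha(k)$ with $k\in2\pi N^{-1}L^*\setminus\{0\}$, because all other eigenvalues, and all terms with $|k|>k_0$, are exponentially suppressed.

If $N/\beta\to\infty$, the sums are Riemann sums. With $c_0$ as in (\ref{debye}),
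$$
\frac{\bf V}{(2\pi)^3}\sum_\alpha{\rm vol}\{k\in\R^3;\ \omega_\alpha(k)\le r\}=c_0r^3 .
$$
The two traces, divided by $\nu$, therefore tend to
$$
3c_0\int_0^\infty\frac{r^3\,dr}{e^r-1}=\frac{\pi^4}5c_0,\qquad
3c_0\int_0^\infty\frac{r^4e^r\,dr}{(e^r-1)^2}=\frac{4\pi^4}5c_0 .
$$
Using (\ref{h}) and restoring $\hslash$ and $K$, we arrive at our main result.

\begin{theorem}\label{main}
Assume {\rm (H1)} and {\rm (H2)}. Let $\sA$ be the Hessian at $\xi=0$ of the ground state energy per cell, in the sense of Proposition \ref{elastic}, and let $\omega_\alpha(k)^2$ be the eigenvalues of the matrix (\ref{acoustic}). Put $r_\alpha(k)=\hslash\omega_\alpha(k)/KT$. As $T\downarrow0$ with $NT$ bounded below,
\begin{align*}
U_N(T)&=\frac{KT}{N^3}\sum_{k,\alpha}\frac{r_\alpha(k)}{e^{r_\alpha(k)}-1}+o(T^4),\\
C_N(T)&=\frac K{N^3}\sum_{k,\alpha}\frac{r_\alpha(k)^2e^{r_\alpha(k)}}{(e^{r_\alpha(k)}-1)^2}+o(T^3),
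\end{align*}
where $k$ runs over $2\pi N^{-1}L^*\setminus\{0\}$. In particular, as $T\downarrow0$ and $NT\to\infty$,
$$
U_N(T)\sim\frac15\pi^4c_0\hslash^{-3}K^4T^4,\qquad C_N(T)\sim\frac45\pi^4c_0\hslash^{-3}K^4T^3 .
$$
\end{theorem}

Since $N$ may grow arbitrarily fast, the theorem covers the usual order of limits, in which $N\to\infty$ first. It then applies to both the upper and the lower limit of $C_N(T)$.

Taking $T$ proportional to $1/N$ instead gives the low-lying spectrum.

\begin{corollary}
For each $j$, the $j$-th eigenvalue of $N(H_N-\mathcal E_N)$ converges, as $N\to\infty$, to the $j$-th smallest of the numbers
$$
\sum_{k\in2\pi L^*\setminus\{0\}}\ \sum_{\alpha=1}^3n_{k,\alpha}\hslash\,\omega_\alpha(k),
$$
where $(n_{k,\alpha})$ runs over the finitely supported families of nonnegative integers. Both lists are counted with multiplicity.
\end{corollary}

\begin{proof}
Take $\hslash=K=1$ and put $Z_N(t)=\tr e^{-tN(H_N-\mathcal E_N)}$. By the theorem with $T=1/tN$, the decreasing functions $-(\log Z_N)'(t)$ converge to $\sum\omega_\alpha(k)/(e^{t\omega_\alpha(k)}-1)$. By Lemma \ref{trace}, $\log Z_N(t)\to0$ as $t\to\infty$, uniformly in $N$. Hence $Z_N(t)\to\prod(1-e^{-t\omega_\alpha(k)})^{-1}$ for every $t>0$. The continuity theorem for Laplace transforms gives the assertion.
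\end{proof}

\section{Harmonic case}

Suppose that $\Psi$ is quadratic. Then $a=\Psi''$ is constant, the minimizer in (\ref{cell}) is nonrandom, and
\begin{equation}\label{harm}
\sA(\xi,\xi)=\min_{p\in\nabla\cR_0}\Psi''[\hat\xi+p].
\end{equation}
The minimization describes the relaxation of the atoms within a cell.

In \cite{SS}, $\Psi(p)=\frac12\sum_{e\in\mathcal F_1}A(e)[p_e]$ with positive definite force constant matrices $A(e)$. It is also assumed there that $\sum_{oe=x}A(e)\otimes v(e)=0$ at each vertex, where $v(e)$ is the edge vector. Under this condition the minimum in (\ref{harm}) is attained when $\hat\xi+p=(\xi v(e))_e$. Hence the matrix (\ref{acoustic}) at $k=2\pi\chi$ equals
$$
\frac{2\pi^2}{m_0}\sum_{e\in E/L}(\chi\cdot v(e))^2A(e),
$$
the sum being over oriented edges. This is the matrix $A_\chi$ of \cite{SS}, so our $c_0$ agrees with theirs. Their specific heat is $\lim_{N\to\infty}C_N(T)$, by the Bloch decomposition. Theorem \ref{main} thus contains their $T^3$-law.

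\section{Final remarks}

The harmonic approximation does not in general give the correct constant. On any crystal lattice, take
$$
\Psi(p)=|p|^2-\sqrt{1+|p|^2}.
$$
Then $\Psi''(0)=1$, and $1<\Psi''(p)<2$ for $p\ne0$. For $\xi\neq0$,
$$
\sA(\xi,\xi)\ge\E\,a[\hat\xi+\gamma_1^\xi]\ge\E|\hat\xi+\gamma^\xi_1|^2\ge\min_{p\in\nabla\cR_0}|\hat\xi+p|^2 .
$$
Equality throughout would force $\gamma_1^\xi$ to be nonrandom, and then $g_1^\infty=0$ almost surely. This is impossible, since $g_1^\infty-\nabla O$ is differentiable in time and $\nabla O$ is not. So every velocity of sound is strictly larger than its harmonic value, and $c_0$ is strictly smaller.

We have not removed the hypotheses (H1) and (H2). The first excludes potentials of quartic growth; we used it for the upper bounds in Lemma \ref{hess}. The second excludes nonconvex interactions such as the Lennard-Jones potential, for which one would first have to show that the quantum ground state is a crystal. Our argument also gives no rate of convergence in Theorem \ref{main}, because the correctors are controlled only by the ergodic theorem.

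\end{document}
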